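\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbf R}\def\C{\mathbf C}\def\Z{\mathbf Z}\def\N{\mathbf N}
\def\Q{\mathbf Q}\def\F{\mathbf F}\def\H{\mathcal H}\def\Sg{\Sigma}
\def\ep{\varepsilon}\def\lm{\lambda}\def\th{\theta}
\def\hb{\hfill$\blacksquare$\medskip}

\title{Non-elliptic closed characteristics on compact convex\\
hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We show that one non-elliptic closed characteristic on a smooth compact
convex hypersurface $\Sg\subset\R^{2n}$ forces infinitely many closed
characteristics, provided its Floquet multipliers on the unit circle satisfy an
arithmetic condition which holds for almost all values. This was known for
hyperbolic closed characteristics. We also show that a non-degenerate $\Sg$ with
finitely many closed characteristics carries at least $\min\{n,4\}$ elliptic
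ones. In particular, if such a $\Sg\subset\R^8$ carries exactly four, then all
of them are elliptic.}
\end{abstract}

{\bf Running title}: Non-elliptic closed characteristics

\section{Introduction and main results}

For $n\ge2$, let $\H(2n)$ consist of the $C^\infty$ hypersurfaces
$\Sg\subset\R^{2n}$ of positive Gauss curvature which bound a compact convex
neighborhood $W$ of the origin. Write $\Sg=H^{-1}(1)$, where $H$ is positively
homogeneous of degree two. Then $H''>0$ away from $0$. A {\it closed
characteristic} on $\Sg$ is a solution $(T,y)$, $T>0$, of
\begin{equation}
\dot y=JH'(y),\qquad H(y)=1,\qquad y(T)=y(0),\qquad
J=\begin{pmatrix}0&-I_n\\ I_n&0\end{pmatrix}.
\end{equation}
It is {\it prime} if $T$ is the minimal period, and $y^m$ stands for the iterate
$(mT,y)$. When we count closed characteristics, we count their images.

Let $P_y\in{\rm Sp}(2n-2)$ be the linearized Poincar\'e map of a prime $(T,y)$.
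We call $y$ {\it elliptic} if all eigenvalues of $P_y$ lie on the unit circle,
{\it hyperbolic} if none does, and {\it strongly non-degenerate} if none is a
root of unity. The hypersurface is {\it non-degenerate} if all its prime closed
characteristics are strongly non-degenerate. We write $R(\phi)$ for the rotation
$\exp(\phi J)$ of $\R^2$ and $\diamond$ for the symplectic direct sum.

This paper is about the following question: {\it does a single non-elliptic
closed orbit force the existence of infinitely many closed orbits?} In 2014,
Ginzburg and G\"urel \cite{GiG} proved that a hyperbolic fixed point of a
Hamiltonian diffeomorphism of $\C P^n$ has this effect, and they raised the
problem of replacing ``hyperbolic'' by ``non-elliptic''. \c Cineli, Ginzburg,
G\"urel and Mazzucchelli \cite{CGGM} proved the theorem on hyperbolic orbits for
a class of Reeb flows which contains those on all $\Sg\in\H(2n)$. For convex
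hypersurfaces, a positive answer is equivalent to the conjecture that all closed
characteristics are elliptic when their number is finite (cf.\ \cite{LoZ},
\cite{WHL}).

When the number is finite, the following is known. In 2002, Long and Zhu
\cite{LoZ} found one elliptic closed characteristic. Two were found by Long
\cite{Lon1} when $n=2$ and there are exactly two, by Wang \cite{Wan} when $n=3$
and there are exactly three, and by Hu and Ou \cite{HuO} in general. Recently
Liu and Ou \cite{LiO} obtained three for non-degenerate $\Sg\in\H(6)$.
\c Cineli, Ginzburg and G\"urel \cite{CGG1} determined the filtered symplectic
homology and proved that there are at least $n$ closed characteristics; see also
\cite{CGG2}. They deduced that all are elliptic if $\Sg$ is non-degenerate,
there are exactly $n$, and the periods satisfy a non-resonance condition.
Resonances among the periods are an obstacle for index theory, because the
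indices of iterates cannot distinguish a block $R(\phi)\diamond R(-\phi)$ from a
hyperbolic one. Our results need no condition on the periods.

\medskip
{\bf Theorem 1.1.} {\it Let $(T,y)$ be a prime closed characteristic on
$\Sg\in\H(2n)$ such that $P_y$ is symplectically conjugate to
\begin{equation}\label{nf}
R(2\pi\th_1)\diamond\cdots\diamond R(2\pi\th_p)\diamond P^h,
\qquad 0\le p\le n-2,
\end{equation}
where the $\th_k$ are irrational and $P^h$ has no eigenvalue on the unit circle.
Suppose that for some $\kappa>0$,
\begin{equation}\label{P}
\{m\th_k\}<m^{-\kappa},\quad 1\le k\le p,\qquad
\mbox{for infinitely many } m\in\N .
\end{equation}
Then $\Sg$ carries infinitely many closed characteristics.}

\medskip
Here $\{\cdot\}$ is the fractional part. Nothing is assumed about the other
closed characteristics. The case $p=0$ is contained in \cite{CGGM}. For $p=1$,
condition (\ref{P}) always holds, by continued fractions. For any $p$ it holds
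whenever $(\th_1,\dots,\th_p)$ is Diophantine, since the Erd\H os--Tur\'an--Koksma
inequality then gives a power bound for the discrepancy of the sequence
$(m\th_1,\dots,m\th_p)$. So it holds for almost every $(\th_1,\dots,\th_p)$.

\medskip
{\bf Theorem 1.2.} {\it If $\Sg\in\H(2n)$ is non-degenerate and carries finitely
many closed characteristics, then at least $\min\{n,4\}$ of them are elliptic.
If moreover $n=4$, and $\Sg$ carries exactly four closed characteristics or is
centrally symmetric, then all closed characteristics on $\Sg$ are elliptic.}

\medskip
We do not answer the question in full. Theorem 1.1 leaves out degenerate orbits
and a null set of multipliers. That set contains all those satisfying a relation
$\sum l_k\th_k\in\Z$ with integers $l_k\ge0$ not all zero.

The proofs start from the idea behind Theorem 1.1 of \cite{Wan}, which builds on
\cite{LoZ}: the consecutive degrees inside a common index jump must be filled by
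homologically visible iterates of different closed characteristics. We use this
quantitatively. The iterates in question have periods which differ by at most
$m^{-b}$, where $m$ is the iteration number and $b>0$. On the other hand, we
show that the Morse theoretic class of a suitable iterate $y^m$ of a
non-elliptic orbit survives on one side for an action interval longer than this.
Section 2 collects the Morse theory and the index theory. Section 3 proves the
survival estimate, which takes the place of the crossing energy theorems of
\cite{GiG} and \cite{CGGM}. It combines an argument of Birkhoff--Lewis type
\cite{BiL} with explicit discs, in the spirit of Hingston's work \cite{Hin}.
The two theorems are proved in Section 4.

Below, $\|\cdot\|$ and $\|\cdot\|_\infty$ are the $L^2$-norm and the supremum
norm over one period. The letters $c,C$ denote positive constants which may
change from line to line and never depend on the iteration number $m$.

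\section{Morse theory and index jumps for closed characteristics}

In Sections 2 and 3 we fix $\Sg\in\H(2n)$ and assume:

\medskip\noindent
(F) {\bf The number of closed characteristics on $\Sg$ is finite.}
\medskip

Let $G$ be the Legendre transform of $H$. It is smooth away from $0$, and
\begin{equation}\label{breg}
c|b|^2\le G(a+b)-G(a)-G'(a)\cdot b\le C|b|^2,\qquad a,b\in\R^{2n}.
\end{equation}
For $\tau>0$ let $E$ be the space $H^1(\R/\tau\Z,\R^{2n})$ modulo constants. Put
\[
A(x)=\frac12\int_0^\tau Jx\cdot\dot x\,dt,\qquad
\Psi(x)=\int_0^\tau G(-J\dot x)\,dt-A(x),
\]
and for $t>0$,
\begin{equation}\label{Y}
Y_t=\Big\{x\in E\ \Big|\ \tau\int_0^\tau G(-J\dot x)<tA(x)\Big\}
=\Big\{\Psi<\frac{t-\tau}{\tau}A\Big\}.
\end{equation}
Rescaling time identifies the sets $Y_t$ defined with different $\tau$. Each
$Y_t$ is invariant under time shifts, and it is the cone over a sublevel set of
Clarke's dual functional on $\{A=1\}$. The critical values of this functional
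are the periods of the closed characteristics (see \cite{Eke}). We call all
other positive numbers {\it regular}.

Let $\mu_-(y^m)$ be the lower semicontinuous extension of the Conley--Zehnder
index. We write $\mu(y^m)$ in the non-degenerate case. The Morse index of $y^m$
is the Ekeland index
\[
i(y^m)=\mu_-(y^m)-n-1 .
\]
It is non-negative and non-decreasing in $m$ (see \cite{Eke}, \cite{Lon2}). Let
$\Delta(y)$ be the mean index. Suppose that $y$ is strongly non-degenerate, and
let $e^{2\pi\sqrt{-1}\th_k}$, $1\le k\le p$, be the Krein positive eigenvalues
of $P_y$ on the unit circle, counted with multiplicity. The sign convention is
that $R(2\pi\th)$ contributes $\th$. Then
\begin{equation}\label{it}
\mu(y^m)=m\Delta(y)+\sum_{k=1}^p(1-2\{m\th_k\}).
\end{equation}
The iterate $y^m$ is {\it good} if $\mu(y^m)-\mu(y)$ is even, and {\it bad}
otherwise.

A closed characteristic is {\it visible} if its local symplectic homology over
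$\Q$ is non-zero. An iterate of a strongly non-degenerate $y$ is visible exactly
when it is good. Convex hypersurfaces are dynamically convex, so the following
theorem applies.

\medskip
{\bf Theorem 2.1.} (Theorem C, Corollary D and Theorem E of \cite{CGG1})
{\it The visible closed characteristics, prime or not, can be listed as
$z_1,z_2,\dots$ with periods $t_1<t_2<\cdots$. The equivariant local homology of
$z_j$ is $\Q$ in the single degree
\[
\deg z_j=n-1+2j\ \ge\ \mu_-(z_j),
\]
and $\deg z_j=\mu(z_j)$ if $z_j$ is non-degenerate. The ratio $\Delta(z_j)/t_j$
does not depend on $j$. For regular $t$, the filtered symplectic homology
$SH^{t}(W;\F)$ is one-dimensional over every field $\F$. Over $\Q$ it lies in
degree $n+2N(t)$, where $N(t)=\#\{j\mid t_j<t\}$.}

\medskip
{\bf Proposition 2.2.} {\it For regular $t>t_1$ and $\F=\Q$ or $\Z_2$, the set
$Y_t$ has the $\F$-homology of the sphere of dimension $2N(t)-1$.}

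\medskip
{\bf Proof.} By the universal coefficient theorem, $SH^t(W;\F)$ lies in degree
$n+2N(t)$ for both fields. The exact sequence relating it to
$H_{*+n}(W,\Sg;\F)$ shows that the positive part $SH^{+,t}(W;\F)$ is $\F$ in the
degrees $n+1$ and $n+2N(t)$, and zero in all others. By \cite{AbK} and
\cite{Mat}, we have $SH^{+,t}_*(W;\F)\cong H_{*-n-1}(Y_t;\F)$. \hb

Let $(T_j,y_j)$, $1\le j\le q$, be the prime closed characteristics which have a
visible iterate, in any order.

\medskip
{\bf Definition 2.3.} {\it An $\eta$-jump is a tuple $(m_1,\dots,m_q)$ of
positive even integers such that $|m_jT_j-m_lT_l|<\eta$ for all $j,l$, and
$|\omega^{m_j}-1|<\eta$ for every eigenvalue $\omega$ of $P_{y_j}$ on the unit
circle.}

\medskip
The next lemma is the common index jump theorem of \cite{LoZ}, with a bound on
the size of the jump.

\medskip
{\bf Lemma 2.4.} {\it {\rm(i)} There are $C,D>0$ with the following property.
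For every large even $m_0$ and every integer $M\ge2$ there is a $(C/M)$-jump
with $m_1=\ell m_0$, where $\ell\in\N$ and $\ell\le M^D$.

{\rm(ii)} If $\eta$ is small, then for every $\eta$-jump there is an even
integer $d$ such that $|m_j\Delta(y_j)-d|\le C\eta$ and
\begin{equation}\label{after}
\mu_-(y_j^l)\ge d+n+1,\qquad l>m_j,\quad 1\le j\le q .
\end{equation}
If $y_j$ is strongly non-degenerate, then also
\begin{equation}\label{before}
\mu(y_j^l)\le d-n-1\quad\mbox{for } l<m_j,\qquad\quad
\mu(y_j^{m_j})=d+p_+-p_- .
\end{equation}
Here $p_+$ and $p_-$ count the $k$ in {\rm(\ref{it})} for which $\{m_j\th_k\}$
is close to $0$ and to $1$, respectively.}

\medskip
{\bf Proof.} (i) Put $\alpha_j=m_0T_1/(2T_j)$. Consider the numbers $\alpha_j$
and $2\alpha_j\th$, where $e^{2\pi\sqrt{-1}\th}$, $0\le\th<1$, runs over the
unit eigenvalues of $P_{y_j}$. Let $D$ be the length of this list. By
Dirichlet's theorem, some $\ell\le M^D$ multiplies all of them to within $1/M$
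of integers. Let $m_j/2$ be the integer nearest to $\ell\alpha_j$.

(ii) Since $m_j$ is even and the unit eigenvalues of $P_{y_j}^{m_j}$ are close
to $1$, the number $m_j\Delta(y_j)$ is within $C\eta$ of an even integer. This
integer does not depend on $j$, because $\Delta(y_j)/T_j$ does not. For small
$\eta$, the eigenvalues $\omega$ which are roots of unity satisfy
$\omega^{m_j}=1$. The iteration formula (Theorem 8.3.1 of \cite{Lon2}) then
gives $\mu_-(y_j^{m_j+1})=d+\mu_-(y_j)$. In the strongly non-degenerate case,
(\ref{it}) gives $\mu(y_j^{m_j-1})=d-\mu(y_j)$ and the value of
$\mu(y_j^{m_j})$. Now use $\mu_-(y_j)\ge n+1$ and the monotonicity of the index.
\hb

\section{The dual action near a non-elliptic closed characteristic}

In this section $(T,y)$ is prime, $P_y$ has the form (\ref{nf}), and
$\mathcal G\subset\R^p/\Z^p$ is the closure of the group generated by
$(\th_1,\dots,\th_p)$. Besides (F) we assume:

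\medskip\noindent
(D) {\bf The Lie algebra of $\mathcal G$ contains a vector $\xi$ with all
$\xi_k>0$.}
\medskip

This holds if along some sequence of integers $m$ all $\{m\th_k\}$ tend to $0$,
or all tend to $1$. Indeed, a point of $\mathcal G$ close to the identity is the
exponential of a small vector in its Lie algebra.

We first show that the Birkhoff normal form in the center directions is linear.
Let $R$ denote the first $p$ blocks of (\ref{nf}), acting on $\C^p$.

\medskip
{\bf Lemma 3.1.} {\it For every $\nu\ge2$ there are smooth Darboux coordinates
$(z,h)\in\C^p\times\R^{2(n-1-p)}$ on a local section at $y(0)$ in which the
Poincar\'e map $\Pi$ has linear part {\rm(\ref{nf})} and
$\Pi(z,0)=(Rz,0)+O(|z|^\nu)$.}

\medskip
{\bf Proof.} We may assume $p\ge1$. The map $\Pi$ has a local center manifold of
any prescribed finite smoothness, and this manifold is symplectic. Choose
Darboux coordinates of high finite smoothness in which it is $\{h=0\}$, and let
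$\psi$ be the restriction of $\Pi$ to it. It suffices to achieve
$\psi(z)=Rz+O(|z|^\nu)$ by symplectic changes of $z$. The total change of
coordinates can then be replaced by a smooth symplectic one with the same
$\nu$-jet.

Suppose that $\psi(z)=Rz+O(|z|^{l-1})$ with $3\le l\le\nu$. Then
\[
\psi(z)=R\big(z+J\nabla K(z)\big)+O(|z|^l),
\]
where $K$ is a homogeneous polynomial of degree $l$. Conjugating $\psi$ by the
time-one map of another such polynomial $F$ replaces $K$ by $K+F-F\circ R$. So
we may assume that $K$ is invariant under $R$, and hence under $\mathcal G$. We
claim that $K=0$. The lemma then follows by induction on $l$.

Suppose that $K\ne0$, and choose $\epsilon=\pm1$ so that $\epsilon K$ is
positive somewhere. Put $I(z)=\frac12\sum\xi_k|z_k|^2$ and $f=I-\epsilon K$. The
function $f$ has a strict local minimum at $0$ and takes negative values. Let
$b>0$ be its mountain pass value. We have
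\begin{equation}\label{AR}
lf-z\cdot\nabla f=(l-2)I .
\end{equation}
Fix a ball $U$ about $0$ such that $(l-2)I>lb+1$ outside $\frac12U$. {\it Every
function $g$ which is $C^1$-close enough to $f$ on $U$ has a critical point in
$\frac12U$ at a definite distance from $0$.} To see this, take a cutoff function
$\beta$ supported in $U$ and equal to $1$ near $\frac12U$. By (\ref{AR}), the
function $f+\beta(g-f)$ satisfies the Palais--Smale condition. It has a mountain
pass critical point with value close to $b$, and at this point $(l-2)I$ is close
to $lb$, again by (\ref{AR}).

Let $\phi_F^\sigma$ denote the flow of a Hamiltonian $F$, and fix a small
$\sigma>0$. The flow of $I$ lies in $\mathcal G$. So there is a sequence
$m\to\infty$ along which $R^m\to\phi_I^{-\epsilon\sigma}$. Define $s=s(m)$ by
$ms^{l-2}=\sigma$, and put $\psi_s(z)=s^{-1}\psi(sz)$. Then
\[
\psi_s=R\circ\big({\rm id}+s^{l-2}J\nabla K+O(s^{l-1})\big)
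\quad\mbox{in } C^1 \mbox{ on bounded sets}.
\]
Since $K$ is $R$-invariant, $R^{-m}\psi_s^m$ is an Euler approximation of
$\phi_K^\sigma$. Therefore
\[
\psi_s^m\to\phi_I^{-\epsilon\sigma}\circ\phi_K^\sigma=\phi^\sigma_{-\epsilon f}
\quad\mbox{in } C^1(2U),
\]
and the intermediate iterates stay bounded. The limit is close to the identity,
and its generating function is $-\epsilon\sigma f+o(\sigma)$ in $C^1(U)$. If
$\sigma$ is small and then $m$ is large, the statement in italics applies to the
generating function of $\psi_s^m$ divided by $-\epsilon\sigma$. Hence $\psi^m$
has a fixed point $z\ne0$ whose whole orbit lies within $O(s)$ of $0$. Thus
periodic points of $\Pi$ accumulate at $0$. This contradicts (F). \hb

Put $B(t)=H''(y(t))$, and let $\Gamma(t)$ be the fundamental solution of
$\dot v=JBv$. Since $H$ is homogeneous of degree two, $y$ and $\dot y$ are
periodic solutions of this equation, and $\Gamma(T)$ is conjugate to
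$I_2\diamond P_y$. So there is a $T$-periodic, invariant and symplectically
orthogonal splitting $\R^{2n}=E^c_t\oplus E^h_t$. The monodromy is
$I_2\diamond R$ on $E_0^c$ and $P^h$ on $E_0^h$. We write $v=v^c+v^h$.

\medskip
{\bf Lemma 3.2.} {\it For every $\nu\ge2$ there is a smooth $T$-periodic family
of symplectic embeddings $\chi_t$ of a ball about $0$, with $\chi_t(0)=y(t)$ and
$D\chi_t(0)=I_{2n}$, which transforms the system $\dot x=JH'(x)$ into the system
with Hamiltonian $\frac12B(t)v\cdot v+k_t(v)$, where}
\begin{equation}\label{k}
|\nabla k_t(v)|\le C(|v|^\nu+|v||v^h|),\qquad
|k_t(v)|\le C(|v|^{\nu+1}+|v||v^h|^2).
\end{equation}

{\bf Proof.} Let $\alpha=\frac12Jx\cdot dx$, and let $\alpha_0$ be the same form
in the coordinates $\zeta=(z,h)$ of Lemma 3.1. After sliding the section along
the flow, we may assume that $\alpha$ restricts to $\alpha_0$ on it. The return
time $T(\zeta)$ satisfies $dT=\Pi^*\alpha_0-\alpha_0$. Hence
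$T(z,0)=T+O(|z|^{\nu+1})$.

The map $(\rho,s,\zeta)\mapsto\sqrt\rho\,\phi_H^s(\zeta)$ pulls $\alpha$ back to
$\rho(ds+\alpha_0)$. So $(\rho-1,s,\sqrt\rho\,\zeta)$ are Darboux coordinates
near $y(0)$. The map $\phi_H^T$ sends $(\rho,s,\zeta)$ to
$(\rho,s+T-T(\zeta),\Pi(\zeta))$. After a linear change, we obtain a symplectic
chart $\chi_0$ with $D\chi_0(0)=I_{2n}$ such that
\[
\chi_0^{-1}\circ\phi_H^T\circ\chi_0=\Gamma(T)\circ g,\qquad
Dg(0)=I_{2n},\qquad g(v)=v+O(|v|^\nu)\ \mbox{ on } E_0^c .
\]
Define $S$ by $g(v)-v=J\nabla S\big((g(v)+v)/2\big)$. Then $S=O(|v|^3)$, and
$\nabla S=O(|v|^\nu)$ on $E^c_0$. The maps $g_\sigma$ generated in the same way
by $\sigma S$ form an isotopy from the identity to $g$, whose Hamiltonian has
the same two properties.

Let $\beta:[0,T]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $T$.
The isotopy $\Gamma(t)\circ g_{\beta(t)}$ has Hamiltonian
$\frac12B(t)v\cdot v+k_t(v)$, where $k_t=O(|v|^3)$ and $\nabla k_t=O(|v|^\nu)$
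on $E^c_t$. Taylor's formula in the variable $v^h$ gives (\ref{k}). Put
$\chi_t=\phi_H^t\circ\chi_0\circ(\Gamma(t)\circ g_{\beta(t)})^{-1}$. Then
$\chi_T=\chi_0$, and the periodic extension is smooth. \hb

Now let $\tau=mT$, and let $Lv=-J\dot v-Bv$ act on $\tau$-periodic functions.
Choose a basis of solutions of $Lv_\lm=\lm Bv_\lm$ which is orthonormal for
$\int Bu\cdot v$. The eigenvalues $\lm$ are repeated according to multiplicity.
For $v=\sum a_\lm v_\lm$ we have $-J\dot v=\sum(1+\lm)a_\lm Bv_\lm$. Hence
\begin{equation}\label{diag}
2A(v)=\sum(1+\lm)a_\lm^2,\qquad
c\|\dot v\|^2\le\sum(1+\lm)^2a_\lm^2\le C\|\dot v\|^2,
\end{equation}
and the Hessian of $\Psi$ at $y^m$ is
\[
\int\big(Lv\cdot v+B^{-1}Lv\cdot Lv\big)=\sum\lm(1+\lm)a_\lm^2 .
\]
The eigenvalue $-1$ belongs to the constants, and the eigenvalue $0$ to the span
of $y$ and $\dot y$. For a large constant $\Lambda$, define closed subspaces by
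the eigenvalues they contain:
\[
\begin{array}{ll}
V^+:\ 0<\lm\le\Lambda, & W^+:\ \lm>\Lambda\ \mbox{ or }\ \lm<-1,\\[2pt]
V^-:\ -1+\Lambda^{-1}\le\lm<0,\qquad & W^-:\ -1<\lm<-1+\Lambda^{-1}.
\end{array}
\]
Thus $\dim(V^-\oplus W^-)=i(y^m)$. By (\ref{diag}), we have
$A(w)\le C\Lambda^{-1}\|\dot w\|^2$ on $W^+$ and $A(w)\ge c\Lambda\|\dot w\|^2$
on $W^-$. By (\ref{breg}), we can therefore fix $\Lambda$, independently of $m$,
so that
\begin{equation}\label{W}
\pm\big(\Psi(x+w)-\Psi(x)-\Psi'(x)w\big)\ge c\|\dot w\|^2,
\qquad x\in E,\quad w\in W^\pm .
\end{equation}
For $v\in V^\pm$ put $[v]^2=\sum|\lm|a_\lm^2$. We say that $m$ has {\it type $+$}
if $\{m\th_k\}\le\frac12$ for all $k$, and {\it type $-$} if
$\{m\th_k\}\ge\frac12$ for all $k$. If $p=0$, every $m$ has both types.

\medskip
{\bf Lemma 3.3.} {\it If $m\ge2$ has type $\pm$, then for all $v\in V^\pm$,}
\[
\|v^h\|+\|Lv\|+\|Lv\|_\infty\le C[v],\qquad
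\|v\|^2\le Cm[v]^2,\qquad \|v\|_\infty^2\le C\log m\,[v]^2 .
\]

{\bf Proof.} For any periodic $v$ we have $\dot v-JBv=JLv$. On $E^h$ this
equation has an exponentially decaying Green's function. Hence
\begin{equation}\label{hyp}
\|v^h\|+\|v^h\|_\infty\le C\|Lv\| .
\end{equation}

We claim that there is no eigenvalue with $0<\pm\lm<c/m$. Consider type $+$; the
other case is symmetric. The form $\int Lv\cdot v$ is the sum of its
restrictions to sections of $E^c$ and of $E^h$. By (\ref{hyp}), the second one
has a spectral gap around $0$ which is independent of $m$. In a $T$-periodic
Floquet frame of $E^c$, the first one is diagonalized by Fourier series, with
eigenvalues
\[
2\pi(l-m\th_k)/\tau,\qquad l\in\Z,\quad 0\le k\le p,\quad \th_0=0 .
\]
The positive ones are at least $\pi/\tau$. So the loop space is a direct sum
$F_1\oplus F_2$, with $\int Lv\cdot v\ge c\|v\|^2/m$ on $F_1$ and
$\int Lv\cdot v\le0$ on $F_2$. If $\lm>0$ and $m\lm$ is small, the form of
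$L-\lm B$ is positive definite on $F_1$ and negative definite on $F_2$. Pairing
$v_1+v_2$ with $v_1-v_2$ shows that it has no kernel. This proves the claim, and
the claim gives $\|v\|^2\le Cm[v]^2$.

For $v\in V^\pm$ we have $Lv=Bu$ with $u=\sum\lm a_\lm v_\lm$. Since the
eigenvalues involved are bounded, $\|u\|+\|\dot u\|\le C[v]$. The Sobolev
inequality and (\ref{hyp}) give the first estimate of the lemma.

Finally, split $v$ into $O(\log m)$ pieces $u$, each involving only eigenvalues
with $\sigma<|\lm|\le2\sigma$ for some $\sigma\ge c/m$. The linear flow preserves
a $T$-periodic Euclidean norm $|\cdot|_t$ on $E^c_t$. Hence
$\big|\frac{d}{dt}|u^c|_t^2\big|\le C|u||Lu|$, and
\[
\|u^c\|_\infty^2\le C\big(m^{-1}\|u\|^2+\|u\|\|Lu\|\big)
\le C\sigma\|u\|^2\le C[u]^2 .
\]
Also $\|u^h\|_\infty\le C[u]$ by (\ref{hyp}). Summing over the pieces and using
the Cauchy--Schwarz inequality gives the last estimate. \hb

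Fix $a>0$. Choose $\nu$ in Lemma 3.2 with $(\nu-1)a>1$, and put
$\varrho=m^{-a}$. We write $\chi(v)$ for the loop $t\mapsto\chi_t(v(t))$.

\medskip
{\bf Proposition 3.4.} {\it If $m$ is large and has type $\pm$, then}
\begin{equation}\label{main}
\pm\Psi(\chi(v)+w)\ge c\big([v]^2+\|\dot w\|^2\big),\qquad
v\in V^\pm,\quad [v]\le\varrho,\quad w\in W^\pm .
\end{equation}

{\bf Proof.} By Lemma 3.3, both $|v|$ and $|Lv|$ are at most
$r=C\varrho\sqrt{\log m}$. Note that $r\to0$ and $mr^{\nu-1}\to0$ as
$m\to\infty$. All error terms below are uniform in $v$ and $w$. Put $x=\chi(v)$
and $e=-J\dot x-H'(x)$. Since $\chi_t$ is symplectic and conjugates the two
systems of Lemma 3.2,
\begin{equation}\label{e}
e=\big(D\chi_t(v)^{\top}\big)^{-1}\big(Lv-\nabla k_t(v)\big).
\end{equation}
By (\ref{k}), we get $|e-Lv|\le C(r|Lv|+r|v^h|+r^{\nu-1}|v|)$. Lemma 3.3 then
gives
\begin{equation}\label{e2}
\|e\|_\infty\le Cr,\qquad \|e-Lv\|=o(1)[v],\qquad
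\int|k_t(v)|\,dt=o(1)[v]^2 .
\end{equation}

Let $\Phi(x)=A(x)-\int H(x)$. Its $L^2$-gradient is $e$. So (\ref{e}), which
holds for all small loops $v$, says that $\Phi(\chi(v))$ and
$\int(\frac12Lv\cdot v-k_t(v))$ have the same differential. Both vanish at
$v=0$, so they are equal. By Legendre duality,
\[
\Psi(x)=\Phi(x)+\int\big(G(H'(x)+e)-G(H'(x))-x\cdot e\big).
\]
Moreover $G'(H'(x))=x$ and $G''(H'(x))=B^{-1}+O(r)$. Thus (\ref{e2}) yields
\[
\Psi(x)=\frac12\int\big(Lv\cdot v+B^{-1}Lv\cdot Lv\big)+o(1)[v]^2
=\frac12\sum\lm(1+\lm)a_\lm^2+o(1)[v]^2 .
\]
Since $1+\lm\ge\Lambda^{-1}$ on $V^\pm$, we obtain $\pm\Psi(x)\ge c[v]^2$.
Similarly,
\[
\Psi'(x)w=\int\big(G'(H'(x)+e)-x\big)\cdot(-J\dot w)
=\int B^{-1}Lv\cdot(-J\dot w)+o(1)[v]\|\dot w\| .
\]
The last integral vanishes, because $v$ and $w$ involve different eigenvalues.
Now (\ref{main}) follows from (\ref{W}). \hb

The next proposition is the survival estimate.

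\medskip
{\bf Proposition 3.5.} {\it Let $m$ be large, $\tau=mT$, $i=i(y^m)$ and
$0<\delta\le m^{-3a}$. The following hold for all small $\ep>0$.

{\rm(i)} If $m$ has type $+$, there is a class
$\gamma\in H^{i+1}(Y_{\tau+\delta},Y_{\tau-\ep};\Z)$ whose reduction modulo $2$
is non-zero. If $y^m$ is bad, then $2\gamma=0$.

{\rm(ii)} If $m$ has type $-$ and $y^m$ is good, then
$H_i(Y_{\tau+\ep},Y_{\tau-\delta};\Q)\ne0$.}

\medskip
{\bf Proof.} (i) Let $D=\{v\in V^+\mid[v]\le\varrho\}$. For $v\in D$ and
$w\in W^+$ we have $A(\chi(v)+w)\le C(\tau+\|\dot w\|^2)$. Since
$\delta=o(\varrho^2)$, it follows from (\ref{Y}) and (\ref{main}) that
\begin{equation}\label{miss}
\big(\chi(D)+W^+\big)\cap Y_\tau=\emptyset,\qquad
\big(\chi(\partial D)+W^+\big)\cap Y_{\tau+\delta}=\emptyset .
\end{equation}
By (\ref{W}) with $x=0$, the set $Y_{\tau+\delta}$ does not meet $W^+$. Neither
does $\chi(D)$, since by (\ref{main}) the equation $\chi(v)+w=0$ would force
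$v=w=0$.

Let $\mathbf S$ be the sphere of rays in the finite-dimensional space $E/W^+$.
Its dimension is $i+1+\dim D$. Let $\pi:E\setminus W^+\to\mathbf S$ be the
projection, and put $f=\pi\circ\chi:D\to\mathbf S$. The sets $Y_t$ are cones, so
(\ref{miss}) says that $\pi$ is a map of pairs
\[
(Y_{\tau+\delta},Y_{\tau-\ep})\to
\big(\mathbf S\setminus f(\partial D),\ \mathbf S\setminus f(D)\big).
\]
By Alexander duality, the singular disc $f$ defines an integral cohomology class
of degree $i+1$ on the second pair. Its value on a relative cycle is the
intersection number with $f$. Let $\gamma$ be the pull-back of this class.

Let $D'$ be a small ball in $V^-\oplus W^-$, so that $\Psi(y^m+u)<0$ for
$0\ne u\in D'$. We choose it invariant under the time shift $\varsigma$ by $T$,
which generates an action of $\Z_m$. Shifting $y^m+D'$ in time gives a map of
the disc bundle $Z=(\R/\tau\Z\times D')/\Z_m$ into $Y_{\tau+\delta}$. For small
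$\ep$ it sends $\partial Z$ into $Y_{\tau-\ep}$, so it is a relative cycle
modulo $2$. On $Z$ we have $\Psi\le0$, with equality only on the zero section.
By (\ref{main}), the maps $\pi|_Z$ and $f$ therefore meet only at the point
$y^m\in Z$ and at $v=0$. They meet transversally there, because
\[
E=\R y\oplus\R\dot y\oplus V^-\oplus W^-\oplus V^+\oplus W^+ .
\]
Hence $\gamma$ is non-zero modulo $2$.

The map $f$ commutes with $\varsigma$, and $\varsigma$ fixes $y$ and $\dot y$. So
$\varsigma^*\gamma$ is $\gamma$ times the determinant of $\varsigma$ on
$V^-\oplus W^-$. The fixed subspace of $\varsigma$ in this space has dimension
$i(y)$, and non-real eigenvalues come in pairs. So the determinant is
$(-1)^{i(y^m)-i(y)}$. On the other hand, $\varsigma$ is homotopic to the identity
through time shifts, which preserve every $Y_t$. If $y^m$ is bad, we conclude
that $\gamma=-\gamma$.

(ii) Consider the $i$-dimensional disc
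\[
D=\big\{\chi(v)+w\ \big|\ v\in V^-,\ w\in W^-,\
[v]^2+\|\dot w\|^2\le\varrho^2\big\}.
\]
Put $g=\int G(-J\dot x)$. For $x\in\partial D$ we have $g\le C\tau$, and
$A(x)\ge g+c\varrho^2$ by (\ref{main}). Since $\delta=o(\varrho^2)$, this gives
$\tau g<(\tau-\delta)A(x)$. So $\partial D\subset Y_{\tau-\delta}$, and $D$
defines a class in $H_i(Y_{\tau+\ep},Y_{\tau-\delta};\Q)$.

The tangent space of $D$ at its center $y^m$ is the negative space
$V^-\oplus W^-$, and by (\ref{main}) the rest of $D$ lies in $Y_\tau$. The time
shifts of $y^m$ form a non-degenerate critical circle. Its negative bundle is
orientable, because $y^m$ is good. By Morse--Bott theory, applied after the
usual finite-dimensional reduction (\cite{Eke}, \cite{AbK}), the disc $D$
generates the degree $i$ local homology of this circle. This is a direct summand
$\Q$ of $H_i(Y_{\tau+\ep},Y_{\tau-\ep};\Q)$. So the class of $D$ is non-zero.
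\hb

\section{Proofs of the main theorems}

{\bf Proof of Theorem 1.1.} Suppose, on the contrary, that (F) holds. Condition
(\ref{P}) implies (D), so Section 3 applies to $y$. Since $y$ is prime and
non-degenerate, it is visible, and we may take $y_1=y$ in Definition 2.3.

Let $m'$ be a large integer satisfying (\ref{P}). Apply Lemma 2.4(i) with
$m_0=2m'$ and with $M$ the integer part of $(m')^{\kappa/(2D)}$. We obtain an
$\eta$-jump with $\eta=C/M$ whose first entry $m=m_1$ satisfies
\[
m'\le m\le2(m')^{1+\kappa/2},\qquad
\{m\th_k\}\le2(m')^{-\kappa/2},\quad 1\le k\le p .
\]
Thus $m$ has type $+$, and $\eta<m^{-b}$ for some $b>0$ independent of $m'$.
Take $a=b/4$ in Section 3, and put $\tau=mT$. Choose
$\delta\in(m^{-b},m^{-3a})$ and a small $\ep>0$ such that $\tau+\delta$ and
$\tau-\ep$ are regular.

The first visible closed characteristic with period greater than $\tau+\delta$
has degree $n+1+2N(\tau+\delta)$. Since $\delta>\eta$, it has the form $y_j^l$
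with $l>m_j$. So (\ref{after}) gives $2N(\tau+\delta)\ge d$. By Proposition 2.2,
the set $Y_{\tau+\delta}$ is a $\Z_2$-homology sphere of dimension at least
$d-1$, and $Y_{\tau-\ep}$ is one of odd dimension. The exact sequence of the
pair yields
\begin{equation}\label{van}
H^l(Y_{\tau+\delta},Y_{\tau-\ep};\Z_2)=0\qquad\mbox{for all odd } l\le d-2 .
\end{equation}
On the other hand, (\ref{before}) gives $\mu(y^m)=d+p$. Since $p\le n-2$, the
Morse index $i=i(y^m)$ satisfies
\[
i+1=d+p-n\le d-2 .
\]
Let $\gamma$ be the class given by Proposition 3.5(i). There are two cases.

\smallskip
{\bf Case 1.} {\it $y^m$ is good.}

Then $y^m$ is visible, so $i$ is even by Theorem 2.1. The reduction of $\gamma$
modulo $2$ contradicts (\ref{van}) with $l=i+1$.

\smallskip
{\bf Case 2.} {\it $y^m$ is bad.}

Then $\gamma\ne0$ and $2\gamma=0$, so $\gamma$ is the Bockstein of a non-zero
$\Z_2$-class of degree $i$. The pair therefore has non-zero $\Z_2$-cohomology in
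both degrees $i$ and $i+1$. One of them is odd, and this contradicts
(\ref{van}). \hb

{\bf Proof of Theorem 1.2.} All prime closed characteristics are now visible.
Apply Lemma 2.4(i) with $m_0=2M$ and let $M\to\infty$. We obtain a sequence of
$\eta$-jumps with $m_j\to\infty$ and $\eta<m_j^{-b}$ for all $j$, where $b>0$ is
fixed.

By Theorem 2.1, each of the $n$ numbers
\[
d-n+1,\quad d-n+3,\quad\dots,\quad d+n-1
\]
is the degree of a visible closed characteristic. By (\ref{after}) and
(\ref{before}), these closed characteristics have the form $y_j^{m_j}$, with $n$
different values of $j$. After passing to a subsequence, we may assume that the
value of $j$ in each position does not depend on $M$. The four numbers
$d\pm(n-1)$ and $d\pm(n-3)$ represent $\min\{n,4\}$ different positions. We show
that the closed characteristic $y=y_j$ in any of these positions is elliptic.
Write $m=m_j$, and recall that $\mu(y^m)=d+p_+-p_-$ with $p_++p_-=p\le n-1$.

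\smallskip
{\bf Case 1.} {\it $\mu(y^m)=d\pm(n-1)$.}

Then $p=n-1$, so $y$ is elliptic. This covers all positions when $n=2$, so from
now on $n\ge3$.

\smallskip
{\bf Case 2.} {\it $\mu(y^m)=d+n-3$.}

Suppose that $y$ is not elliptic. Since $p\equiv n-3$ modulo $2$, we must have
$p=p_+=n-3$ and $p_-=0$. If an eigenvalue $e^{2\pi\sqrt{-1}\th}$ of $P_y$ had
indefinite Krein type, then both $\th$ and $-\th$ would occur among the $\th_k$,
and so $p_+$ and $p_-$ would both be positive. Hence all unit eigenvalues are
Krein definite, and $P_y$ has the form (\ref{nf}). Moreover
$\{m\th_k\}\le C\eta\le Cm^{-b}$ for all $k$ along our sequence. So (\ref{P})
holds, and Theorem 1.1 contradicts the finiteness assumption.

\smallskip
{\bf Case 3.} {\it $\mu(y^m)=d-n+3$.}

Suppose that $y$ is not elliptic. As in Case 2, we get $p=p_-=n-3$, and $P_y$
has the form (\ref{nf}). Now all $\{m\th_k\}$ tend to $1$ along the sequence.
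Thus (D) holds and $m$ has type $-$. Take $a=b/4$, $\tau=mT_j$ and $i=i(y^m)$.
Choose $\delta\in(m^{-b},m^{-3a})$ and a small $\ep>0$ such that $\tau-\delta$
and $\tau+\ep$ are regular.

By Theorem 2.1 we have $i=2N(\tau+\ep)-2$. The visible closed characteristic of
degree $d-n+1$ has period in $(\tau-\eta,\tau)$. Since $\delta>\eta$, it follows
that $N(\tau-\delta)\le N(\tau+\ep)-2$. By Proposition 2.2, the set
$Y_{\tau+\ep}$ is a rational homology sphere of dimension $i+1$, and
$Y_{\tau-\delta}$ is one of dimension at most $i-3$. Therefore
\[
H_i(Y_{\tau+\ep},Y_{\tau-\delta};\Q)=0 .
\]
Since $y^m$ is visible, it is good, and this contradicts Proposition 3.5(ii).

\smallskip
This proves the first assertion. If $n=4$ and there are exactly four closed
characteristics, then they are all elliptic. Finally, a centrally symmetric
non-degenerate $\Sg\in\H(8)$ with finitely many closed characteristics carries
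exactly four, by Theorem B of \cite{CGG1}. \hb

\end{document}
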